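\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\mg{\mathfrak g}\def\mh{\mathfrak h}\def\mn{\mathfrak n}
\def\md{\mathfrak d}\def\mD{\mathfrak D}\def\me{\mathfrak e}\def\mE{\mathfrak E}
\def\ms{\mathfrak s}\def\mz{\mathfrak z}\def\mfu{\mathfrak u}
\def\tg{\widetilde{\mathfrak g}}
\def\cG{\mathcal G}\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cL{\mathcal L}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\la{\lambda}\def\si{\sigma}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\PP{\mathbb P}
\def\Aut{\operatorname{Aut}}\def\ad{\operatorname{ad}}
\def\hgt{\operatorname{ht}}\def\supp{\operatorname{supp}}

\begin{document}

\begin{center}
{\Large\bf Automorphisms of Kac-Moody flag varieties\\ and derivations of their coordinate rings}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
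\end{center}

\begin{abstract}
We determine the automorphism group of the flag ind-variety $G/P$ for every complex symmetrizable Kac-Moody group $G$ of affine or indefinite type and every proper parabolic subgroup $P$. The finite dimensional case is a theorem of M.~Demazure. Up to diagram automorphisms the group does not depend on $P$, and it is strictly larger than the complete Kac-Moody group, which in indefinite type is not even normal in it. The corresponding Lie algebra extends the Kac-Moody algebra by a direct sum of integrable lowest weight modules, whose multiplicities we compute.

\medskip
\noindent\emph{Keywords}: Kac-Moody group, flag variety, automorphism, derivation, nilradical

\noindent\emph{Mathematics Subject Classification} 2020: 14M15, 17B56, 17B67, 20G44.
\end{abstract}

\section{Introduction}

Let $A=(a_{ij})_{i,j\in I}$ be an indecomposable symmetrizable {\it generalized Cartan matrix} (GCM), and let $\mg=\mn^-\oplus\mh\oplus\mn^+$ be its {\it Kac-Moody algebra} over $\C$. We follow \cite{Kac} for the notation $e_i$, $f_i$, $\a_i$, $\a_i^\vee$, $\mg'$, $\Delta_+$, $Q$, $Q^+$, $W$, $\rho$, $\hgt$ and $\supp$. The invariant form satisfies $(\a_i|\a_i)>0$. We say that $A$ is of {\it infinite type} if it is affine or indefinite. Put
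$$K=\{0\ne\g\in Q^+\mid \g(\a_i^\vee)\le0\ (i\in I),\ \supp\g\text{ is connected}\}.$$
For $\g\in K$, let $L^-(\g)$ be the simple module of lowest weight $\g$.

Fix fundamental weights $\Lambda_i$ and put $P^+=\sum_i\Z^+\Lambda_i$, where $\Z^+=\{0,1,\dots\}$. For $\la\in P^+$, let $L(\la)$ be the simple module with highest weight vector $v_\la$. We regard $L(\la+\mu)$ as a submodule of $L(\la)\otimes L(\mu)$ by setting $v_{\la+\mu}=v_\la\otimes v_\mu$. An element $\xi$ of $T={\rm Hom}(Q,\C^\times)$ acts on $L(\la)_{\la+\b}$ by $\xi(\b)$. The {\it Kac-Moody group} $G$ is generated by $T$ and the operators $\exp(te_i)$, $\exp(tf_i)$ on these modules. When it acts on projective spaces we take it modulo scalars.

For a proper subset $J\subset I$ put $\la_J=\sum_{i\notin J}\Lambda_i$. The {\it flag variety} $X_J=G/P_J$ is the orbit of $x_J=[v_{\la_J}]$ in $\PP(L(\la_J))$. We write $B=P_\emptyset$. The closures of the Bruhat cells $Bwx_J$ are the {\it Schubert varieties}, and they make $X_J$ an ind-variety. An isomorphism of flag varieties is a bijection which, like its inverse, restricts on each Schubert variety to a morphism into some Schubert variety. We denote by $\Aut(A)$ the group of diagram automorphisms, and by $\Aut(A,J)$ the stabilizer of $J$ in it.

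Our purpose is to determine $\Aut(X_J)$. In finite type this group is $\Aut(A,J)\ltimes G$, apart from exceptions in types $B_l$, $C_l$ and $G_2$ (cf.~\cite{De}). The problem has also been solved for the ind-varieties of generalized flags of $SL(\infty)$, $O(\infty)$ and $Sp(\infty)$ (cf.~\cite{IP}), and the Schubert varieties in $G/B$ have been classified up to isomorphism (cf.~\cite{RS}). In affine type it is well known that changes of the loop coordinate act on $X_J$. We know of no earlier determination of $\Aut(X_J)$ for any indefinite $A$. The closest work is that of M.~Cederwall and J.~Palmkvist, who found in tensor hierarchy algebras an extension of an over-extended Kac-Moody algebra by one fundamental module, generated by a Virasoro operator (cf.~\cite{CP1},\cite{CP2}).

We prove that for $A$ of infinite type and for every proper $J$,
$$\Aut(X_J)=\Aut(A,J)\ltimes\cG,\qquad \cG=G\cdot\exp\Big(\prod_{\b>0}\md_\b\Big).$$
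Here $\md=\bigoplus_\b\md_\b$ is a Lie algebra which does not depend on $J$. It contains $\mg$ and a finite dimensional central subalgebra $\mz$, and
$$\md/(\mg+\mz)\simeq\bigoplus_{\g\in K}L^-(\g)^{\oplus m_\g}.$$
We compute every $m_\g$. If $(\g|\g)<0$, then $m_\g=-\sum_{w\in W}\det(w)\dim\mn^+_{\g+w\rho-\rho}$.

We use the following known results.

(F1) The Serre relations present $\mn^\pm$. For $\la\in P^+$ we have $L(\la)=U(\mn^-)/\sum_iU(\mn^-)f_i^{\la(\a_i^\vee)+1}$. Integrable modules in the category $\mathcal O$ are completely reducible (cf.~\cite{Kac}, 9.11, 10.4, 10.7).

(F2) The cone $\cV_\la=\C\cdot Gv_\la$ consists of the $x\in L(\la)$ with $x\otimes x\in L(2\la)$. An equivalent condition is $\Omega(x\otimes x)=(\la|\la)x\otimes x$, where $\Omega$ is the Casimir tensor of $\mg$. Here $A$ may be decomposable (cf.~\cite{PK}; \cite{Ku}, 10.1).

(F3) Let $\la\in P^+$ vanish on $\a_j^\vee$ for $j\in J$. Then $gx_J\mapsto[gv_\la]$ is a morphism $p_\la:X_J\to\PP(L(\la))$. It is an isomorphism onto $\PP(\cV_\la)$ if $\la(\a_i^\vee)>0$ for all $i\notin J$. Put $\cL_\la=p_\la^*\mathcal O(1)$. For a Schubert variety $Y$, we have $H^1(Y,\mathcal O_Y)=0$, and $H^0(Y,\cL_\la)^*$ is the linear span of $p_\la(Y)$ in $L(\la)$ (cf.~\cite{Ku}, Chapters VII, VIII; \cite{Mat}).

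In Section 2 we define $\md$ and reduce its structure to the homology of the nilradical (see Theorem 2.4). In Section 3 we compute the numbers $m_\g$ (see Theorem 3.3). Section 4 treats $G/B$ (see Theorems 4.2 and 4.3). In Section 5 we lift automorphisms from $G/P_J$ to $G/B$ and obtain the general result (see Theorem 5.2).

The three types behave quite differently. The quotient $\md/(\mg+\mz)$ is zero in finite type, and it is a sum of one dimensional modules in affine type. In indefinite type it is a sum of infinitely many infinite dimensional modules, and $\md/\mz$ is a simple Lie algebra when $A$ is nonsingular.

\section{Derivations of the coordinate ring}

In this section $A$ may be of any type. Let $(M,J)$ be either $(P^+,\emptyset)$ or $(\Z^+\la_J,J)$. The second choice is needed only in Section 5. Let $\mD(M)$ be the Lie algebra of families $D=(D_\la)_{\la\in M}$, with $D_\la\in{\rm End}\,L(\la)$, such that $D_\la\otimes1+1\otimes D_\mu$ restricts to $D_{\la+\mu}$ on $L(\la+\mu)$.

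We say that $D$ is homogeneous of degree $\b\in Q$ if it shifts all weights by $\b$. The transposes of such families are the homogeneous derivations of the coordinate ring $\bigoplus_{\la\in M}L(\la)^\vee$ which preserve each summand, where $\vee$ denotes the graded dual. Every $D\in\mD(M)$ is the locally finite sum of its homogeneous components, and these lie in $\mD(M)$. Let $\md(M)$ be the span of the homogeneous elements.

Let $\mz$ be the subalgebra of scalar families, and let $\ms$ be the subalgebra of those $D\in\mD(M)$ which kill every $v_\la$. Let $\tg$ be the sum of $\mz$ and the image of $\mg$. The kernel of $\mg\to\md(M)$ is an ideal not containing $\mg'$, so it is central, and we may regard $\mn^\pm$ as subalgebras of $\md(M)$. Conjugation by $\tilde s_i=\exp(f_i)\exp(-e_i)\exp(f_i)$ preserves $\tg$ and changes degrees by the reflection $s_i$.

Let $\mfu^-$ be the sum of the $\mg_{-\a}$ with $\a\in\Delta_+$ and $\supp\a\not\subset J$. For $\a\in\Delta_+$, $x\in\mg_\a$ and $0\ne y\in\mg_{-\a}$ we have $xyv_\la=(x|y)(\la|\a)v_\la$. Together with (F1) this gives
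\begin{equation}\label{kill}
yv_\la=0\iff(\la|\a)=0.
\end{equation}

\begin{lem}
Let $0\ne\b\in Q$, and let $u_\la\in L(\la)_{\la+\b}$ $(\la\in M)$ satisfy $u_{\la+\mu}=u_\la\otimes v_\mu+v_\la\otimes u_\mu$. Then there is a unique $y\in\mfu^-_\b$ with $u_\la=yv_\la$ for all $\la\in M$.
\end{lem}

\begin{proof}
Call $\la$ large if $\la(\a_i^\vee)\ge|\hgt\b|$ for all $i\notin J$. By (F1), the map $U(\mfu^-)\to L(\la)$ is then bijective in heights of absolute value at most $|\hgt\b|$. Write $u_\la=y_\la v_\la$ with $y_\la\in U(\mfu^-)_\b$. For large $\la$ and $\mu$, the coproduct of $y_{\la+\mu}$ is $y_\la\otimes1+1\otimes y_\mu$. Applying the counit gives $y_\la=y_\mu=y_{\la+\mu}$. This element $y$ is primitive, so $y\in\mfu^-$. For arbitrary $\mu$ and large $\la$, the equality $u_{\la+\mu}=y(v_\la\otimes v_\mu)$ gives $u_\mu=yv_\mu$. Uniqueness follows from (\ref{kill}).
\end{proof}

Apply the lemma to the components of $(Dv_\la)_\la$. By (\ref{kill}) for $\la=\la_J$, only finitely many are nonzero. The component of degree $0$ defines an element of $\mz$. Hence
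\begin{equation}\label{dec}
\mD(M)=\mfu^-\oplus\mz\oplus\ms .
\end{equation}
Call a homogeneous $D'\in\ms$ {\it terminal} if $[D',f_i]\notin\ms$ for some $i$. If $D$ and all its iterated brackets with the $f_i$ kill every $v_\la$, then $D=0$. Therefore, for every nonzero homogeneous $D\in\ms$,
\begin{equation}\label{term}
\text{some }[\cdots[D,f_{i_1}],\dots,f_{i_k}]\ \ (k\ge0)\text{ is terminal.}
\end{equation}

Until Section 5 we take $M=P^+$, and we write $\mD$ and $\md$.

\begin{lem}
Every nonzero homogeneous element of $\ms$ has degree in $Q^+$. Moreover $\md_\b=\tg_\b$ unless $0\ne\b\in Q^+$.
\end{lem}

\begin{proof}
Let $D'$ be terminal with $[D',f_i]\notin\ms$. For $j\ne i$, both $D'$ and $f_i$ kill $v_{\Lambda_j}$. By (\ref{kill}), the $\mn^-$-component of $[D',f_i]$ lies in $\C f_i$. So $[D',f_i]$ has degree $0$ or $-\a_i$, and $D'$ has degree $\a_i$ or $0$. Now (\ref{term}) gives the first assertion, and (\ref{dec}) gives the second for $\b\notin Q^+$. If $D\in\md_0$, then $[D,f_i]\in\md_{-\a_i}=\C f_i$. After subtracting an element of $\mh$, the family $D$ commutes with all $f_i$, and so it lies in $\mz$.
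\end{proof}

An element of $\md_\b$ with $\b>0$ is determined by its brackets with the $f_i$. By induction, every $\md_\b$ is finite dimensional. The weights of the $\mg$-module $\md/\tg$ lie in $Q^+\setminus\{0\}$, so each $f_i$ is locally nilpotent on it. Conjugating by $\tilde s_i$, we get the same for $e_i$. By (F1) and the Chevalley involution, $\md/\tg$ is a direct sum of simple lowest weight modules.

Let $\g$ be one of the lowest weights. Then $\g(\a_i^\vee)\le0$ for all $i$, so each connected component of $\supp\g$ has at least two nodes. If $D\in\md_\g$ represents a lowest weight vector, the $[D,f_i]$ lie in $\tg$ and are not all zero. Thus some $\g-\a_i$ is a root. Its support is connected and meets every component of $\supp\g$. Hence $\g\in K$. Let $m_\g$ be the multiplicity of $L^-(\g)$.

\begin{lem}
For $\g\in K$, we have $m_\g=\dim H^1(\mn^-,(\mn^-)^\vee)_\g$.
\end{lem}

\begin{proof}
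Put $Z_\g=\{D\in\md_\g\mid[D,\mn^-]\subset\tg\}$, so that $m_\g=\dim Z_\g/\mg_\g$.

\medskip\noindent{\bf Claim 1}. {\it The map $D\mapsto\ad D|_{\mn^-}$ is a bijection from $Z_\g$ onto the space of derivations $c:\mn^-\to\tg$ of degree $\g$.}

We have already seen that it is injective. Given $c$, define $\widetilde D_\la:U(\mn^-)\to L(\la)$ by
$$\widetilde D_\la(x_1\cdots x_k)=\sum_sx_1\cdots x_{s-1}\,c(x_s)\,x_{s+1}\cdots x_kv_\la\qquad(x_s\in\mn^-).$$
This is well defined because $c$ is a derivation. Put $n=\la(\a_i^\vee)+1$. Since $\supp\g\not\subset\{i\}$, the weight $\la+\g-n\a_i$ does not occur in $L(\la)$. Hence $\widetilde D_\la(uf_i^n)=u\widetilde D_\la(f_i^n)=0$ for all $u\in U(\mn^-)$. By (F1) we obtain $D_\la\in{\rm End}\,L(\la)$ with $D_\la v_\la=0$ and $[D_\la,x]=c(x)$ for $x\in\mn^-$. The operator $D_\la\otimes1+1\otimes D_\mu$ kills $v_{\la+\mu}$, and its bracket with $x$ restricts to $c(x)$ on $L(\la+\mu)$. So it restricts to $D_{\la+\mu}$, and Claim 1 follows.

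\medskip\noindent{\bf Claim 2}. {\it The weights $\g-\a_i$ and $\g-(1-a_{ij})\a_i-\a_j$ $(i\ne j)$ are neither zero nor negative roots.}

This is clear for $\g-\a_i$. If it fails for the second weight, then $\g=k\a_i+\a_j$ with $k\ge1$ and $k\ge-a_{ij}$. This gives $\g(\a_i^\vee)>0$, which is impossible.

\medskip
A derivation of degree $\g$ on $\mn^-$ is given by its values on the $f_i$, subject to one equation for each Serre relation. These values and equations have the weights listed in Claim 2. Hence the derivations of degree $\g$ into $\tg$ are the same as those into $\tg/(\mn^-+\mh+\mz)\simeq(\mn^-)^\vee$. The inner ones correspond to $\mg_\g$.
\end{proof}

After dualizing and applying the Chevalley involution, we can collect these results as follows.

\begin{thm}
Let $A$ be an indecomposable symmetrizable GCM. Then, as $\mg$-modules,
$$\md/\tg\simeq\bigoplus_{\g\in K}L^-(\g)^{\oplus m_\g},\qquad m_\g=\dim H_1(\mn^+,\mn^+)_\g .$$
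\end{thm}

\noindent{\bf Remark 1}. In finite type $K$ is empty, and $\md=\tg$. The use of $H^1(\mn^-,\mg)$ to detect additional symmetries is familiar from the theory of Tanaka prolongation (cf.~\cite{Ya}).

\section{Multiplicities in $\md/\tg$}

In this section we put $\mn=\mn^+$ and compute $H_*(\mn,\mn)_\g$ by means of the Laplacian of a K\"ahler metric. This method comes from \cite{Te} and \cite{FGT}. Lemma 3.1 is a form of Slofstra's formula (cf.~\cite{Sl}, Section 4), which we prove in our normalization. The vanishing theorem of \cite{Sl} assumes affine support. Lemma 3.2 supplies the positivity needed for indefinite support.

Let $x\mapsto x^*$ be the negative of the compact involution of $\mg$, so that $e_i^*=f_i$. The Hermitian form $\langle x,y\rangle=(x|y^*)$ is positive definite on $\mn$ (cf.~\cite{Kac}, 11.7). Choose an orthonormal basis of root vectors $z_a\in\mg_{\b_a}$. Let $\eta$ be the derivation of $\mn$ which multiplies $\mg_\a$ by $\hgt\a$, and put $\eta_a=\hgt\b_a$. Write $x=x_-+x_0+x_+$ for the triangular decomposition. Invariance of the form gives
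\begin{equation}\label{inv}
\sum_b[x,z_b]\otimes z_b^*=\sum_bz_b\otimes[z_b^*,x]_-\qquad(x\in\mn).
\end{equation}

Give $C_k=\Lambda^k\mn\otimes\mn$ the form induced by $\langle\eta\,\cdot,\cdot\rangle$ on the exterior factors and by $\langle\cdot,\cdot\rangle$ on the last factor. Let $\varepsilon_a$ be exterior multiplication by $z_a$, and let $\iota_a$ be the contraction with $\iota_a(z_b)=\delta_{ab}$.

For $x,y\in\mn$ put $x\circ y=\eta^{-1}[x,\eta y]$. Then $x\circ y-y\circ x=[x,y]$. We define $\theta(x)$, linear in $x\in\mg$, on each factor and extend it by the Leibniz rule. For $x\in\mn$, it is $y\mapsto x\circ y$ on the exterior factors and $\ad x$ on the last. For $x\in\mn^-$, it is $y\mapsto[x,y]_+$ on every factor. For $x\in\mh$, it is zero. Then $\theta(z_a^*)$ is adjoint to $\theta(z_a)$. The homology differential (up to sign) and its adjoint are
$$\partial=\sum_a\theta(z_a)\iota_a,\qquad\partial^\dagger=\sum_b\eta_b^{-1}\varepsilon_b\theta(z_b^*).$$
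We work in a fixed weight $\g$, where all sums below are finite.

\begin{lem}
We have $\partial\partial^\dagger+\partial^\dagger\partial=\square_1+\square_2$, where $\square_1$ is positive semidefinite. The operator $\square_2$ is the sum, over the exterior factors $x\in\mg_\a$, of the following operation on $x$ and the last factor $y\in\mg_\b$:
$$x\otimes y\mapsto-(\a|\g-\a)\,\eta^{-1}x\otimes y+(\a|\b)\,\eta^{-1}y\otimes x .$$
\end{lem}

\begin{proof}
Put $S=\sum_a\eta_a^{-1}\theta(z_a)\theta(z_a^*)$, which is positive semidefinite. Commuting $\varepsilon_b$ to the left and using (\ref{inv}), we get
$$\partial\partial^\dagger=S-\sum_{a,b}\eta_b^{-1}\varepsilon_b\Big(\theta(z_a)\iota_a\theta(z_b^*)+\iota_a\theta([z_b^*,z_a]_-)\Big).$$
Next we commute $\iota_a$ to the right, using $[\iota_a,\theta(x)]=\sum_c([x,z_c]|z_a^*)\iota_c$ for $x\in\mn^-$. Define $\kappa x=\sum_a[z_a,[z_a^*,x]_+]$ for $x\in\mn$. Since $\sum_a([[z_b^*,z_a]_-,z_c]|z_a^*)=-(z_b^*|\kappa z_c)$, we obtain
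\begin{equation}\label{lap}
\partial\partial^\dagger+\partial^\dagger\partial=S+(\eta^{-1}\kappa)_\Lambda+\sum_{a,b}\eta_b^{-1}\varepsilon_b\Theta_b(z_a)\iota_a .
\end{equation}
Here the subscript $\Lambda$ denotes the sum over the exterior factors, and
$$\Theta_b(x)=[\theta(z_b^*),\theta(x)]-\theta([z_b^*,x]).$$
This operator acts factor by factor. By the Jacobi identity, on the last factor
$$\Theta_b(x)y=[[z_b^*,x]_0,y]+[x,[z_b^*,y]_0+[z_b^*,y]_-]_+ ,$$
while on an exterior factor
$$\Theta_b(x)y-\Theta_b(y)x=[[z_b^*,x]_0,y]-[[z_b^*,y]_0,x].$$
On the exterior factors only this antisymmetrization enters (\ref{lap}). Now $[z_b^*,z_a]_0$ acts in weight $\mu$ by $-\delta_{ab}(\b_a|\mu)$. Hence the terms $\ad[z_b^*,x]_0$, on all factors together, give the first term of $\square_2$. By (\ref{inv}), the remaining term on the last factor gives
$$x\otimes y\mapsto(\a|\b)\,\eta^{-1}y\otimes x+\sum_b\eta^{-1}[z_b,y]\otimes[z_b^*,x]_+ .$$
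The first summand completes $\square_2$. The second, added to $\eta^{-1}\kappa x\otimes y$, is the value at $x\otimes y$ of
$$(\eta^{-1}\otimes1)\sum_b(\ad z_b\otimes1)(1+\tau)(\ad z_b\otimes1)^*,$$
where $\tau$ is the flip and the adjoint refers to $\langle\cdot,\cdot\rangle$. Since $1+\tau\ge0$, this operator is positive semidefinite for $\langle(\eta\otimes1)\,\cdot,\cdot\rangle$. Its sum over the exterior factors, added to $S$, is $\square_1$.
\end{proof}

\begin{lem}
Let $\g\in K$ with $(\g|\g)<0$, and let $\g=\g_0+\cdots+\g_k$ with $\g_s\in\Delta_+$ and $k\ge2$. The matrix $N_{st}=(\g_s|\g_t)-\delta_{st}(\g_s|\g)$ is positive semidefinite, and its diagonal entries are positive. If no real root occurs twice among the $\g_s$, then its rank is at least $2$.
\end{lem}

\begin{proof}
Write $\g=\sum k_i\a_i$ and $\g_s=\sum k_{si}\a_i$, with $i\in\supp\g$. For real numbers $x_0,\dots,x_k$, put $y_i=\sum_sk_{si}x_s/k_i$. Expansion of the right side shows that
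$$\sum_{s,t}N_{st}x_sx_t=-\frac12\sum_{i\ne j}(\a_i|\a_j)k_ik_j(y_i-y_j)^2-\sum_{i,s}(\a_i|\g)k_{si}(x_s-y_i)^2\ \ge\ 0 .$$
The support of $\g$ is connected. So $(x_s)$ lies in the kernel exactly when, for some $y$, we have $\sum x_s\g_s=y\g$ and $x_s=y$ whenever $(\g_s|\g)<0$. For a unit vector this would force $\g_s=\g$. Hence $N_{ss}>0$.

Put $Z=\{s\mid(\g_s|\g)=0\}$, so that $|Z|\le k$. The kernel is the direct sum of the constant vectors and the linear relations among the $\g_s$ with $s\in Z$. Therefore
\begin{equation}\label{rk}
{\rm rank}\,N=k-|Z|+{\rm rank}\{\g_s\mid s\in Z\}.
\end{equation}
These $\g_s$ are supported on $\{i\in\supp\g\mid(\a_i|\g)=0\}$, a proper subset of $\supp\g$. Let $C$ be a connected component of this subset, and put $\g_C=\sum_{i\in C}k_i\a_i$. The numbers $(\g_C|\a_i)=-(\g-\g_C|\a_i)$ for $i\in C$ are nonnegative and not all zero. So $C$ is of finite type (cf.~\cite{Kac}, 4.3), and the $\g_s$ with $s\in Z$ are real. Two distinct positive real roots are linearly independent. Thus (\ref{rk}) equals $k$ if $|Z|\le1$, and it is at least $2$ if $|Z|\ge2$.
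\end{proof}

If $\g\in K$ and $(\g|\g)=0$, then $\g$ is orthogonal to the simple roots in its support. So the support is affine, and $\g$ is a multiple of its null root $\delta$. For this case we need the following result of Fialowski, reproved by Morita and Zhao (cf.~\cite{Fi}; \cite{MZ}, Theorem 3.4(ii)).

(F4) In affine type $X_N^{(r)}$, the derivations of $\mn^+$ of degree $k\delta$ $(k>0)$, modulo inner ones, form a space of dimension $1$ if $r\mid k$, and of dimension $0$ otherwise.

\begin{thm}
Let $A$ be an indecomposable symmetrizable GCM, and let $\g\in K$.

(i) If $(\g|\g)<0$, then
$$m_\g=-\sum_{w\in W}\det(w)\dim\mn^+_{\g+w\rho-\rho}.$$

(ii) If $\supp\g$ is of affine type $X_N^{(r)}$ and $\g=k\delta$, then $m_\g=1$ if $r\mid k$, and $m_\g=0$ otherwise.

(iii) If $A$ is of infinite type, then $m_\g>0$ for infinitely many $\g$.
\end{thm}

\begin{proof}
(i) We show that the self-adjoint operator $\square_2$ has only positive eigenvalues on $(C_k)_\g$ for $k\ge2$. There are two kinds of basis monomials.

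{\bf Case 1}: The indices $a_0,\dots,a_k$ are distinct. Put $\g_s=\b_{a_s}$ and
$$\omega_s=(-1)^sz_{a_0}\wedge\cdots\widehat{z_{a_s}}\cdots\wedge z_{a_k}\otimes z_{a_s}.$$
Then
$$\square_2\omega_s=\sum_{t\ne s}\frac{N_{tt}}{\hgt\g_t}\,\omega_s-\sum_{t\ne s}\frac{N_{ts}}{\hgt\g_s}\,\omega_t .$$
So the matrix of $\square_2$ on the span of the $\omega_s$ is ${\rm tr}(N')-N'$, where $N'=N\,{\rm diag}(\hgt\g_s)^{-1}$. Real roots have multiplicity one. By Lemma 3.2, the eigenvalues of $N'$ are therefore nonnegative, and at least two of them are positive. Hence those of ${\rm tr}(N')-N'$ are positive.

{\bf Case 2}: The monomial is $z_{a_1}\wedge\cdots\wedge z_{a_k}\otimes z_{a_0}$ with $a_0=a_1$. It is an eigenvector with eigenvalue
$$\frac{N_{11}+N_{01}}{\hgt\g_1}+\sum_{t\ge2}\frac{N_{tt}}{\hgt\g_t}.$$
This is positive, since $2(N_{11}+N_{01})=N_{00}+2N_{01}+N_{11}\ge0$ and $N_{22}>0$.

By Lemma 3.1, $H_k(\mn,\mn)_\g=0$ for $k\ge2$. Also $H_0(\mn,\mn)_\g=0$, as $\g$ is not a simple root. So $-m_\g$ is the Euler characteristic of $(C_*)_\g$. The denominator identity $\sum_k(-1)^k{\rm ch}\,\Lambda^k\mn=\sum_w\det(w)e^{\rho-w\rho}$ now gives (i).

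(ii) Put $I'=\supp\g$, and let $\mn'$ be generated by the $e_i$ with $i\in I'$. Take $D$ in the space $Z_\g$ of Lemma 2.3. For $i\in I'$, the class of $D$ in $\md/\tg$ is killed by $f_i$ and $\a_i^\vee$, and hence by $e_i$. So $\ad D$ is a derivation of $\mn'$ of degree $k\delta$. Suppose that it equals $\ad z$ with $z\in\mg_\g$. For $j\in I'$, the element $[D-z,f_j]$ then lies in the center of $\mn'$, which is zero. For $j\notin I'$ it vanishes because of its degree. Thus $D=z$, and (F4) gives the upper bound for $m_\g$.

For the lower bound, consider any $\g\in K$. Suppose that $\Phi\ne0$ is an invariant symmetric bilinear form on $\mn^-$ which pairs $\mg_{-\a}$ with $\mg_{-\b}$ only when $\a+\b=\g$. Then $c(x)=(\hgt\a)\Phi(x,\cdot)$, for $x\in\mg_{-\a}$, defines a derivation $\mn^-\to(\mn^-)^\vee$. We have $c(x)(y)+c(y)(x)=(\hgt\g)\Phi(x,y)$, whereas this sum vanishes for an inner derivation. So $m_\g>0$ by Lemma 2.3. In the loop realization of an affine algebra, the form $(x\otimes t^{-a},y\otimes t^{-b})\mapsto\delta_{a+b,k}(x|y)$ is such a $\Phi$ for $\g=k\delta$ when $r\mid k$.

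(iii) By the classification of finite and affine diagrams, there are a subset $I'\subset I$ and an affine GCM $A'=(a'_{ij})_{i,j\in I'}$ with $a_{ij}\le a'_{ij}$. By (F1), $\mn^-$ maps onto the corresponding algebra for $A'$. (Such surjections are studied in \cite{Mar}.) The positive multiples of the null root of $A'$ lie in $K$. Pulling back the forms just constructed proves (iii).
\end{proof}

\noindent{\bf Remark 2}. For $E_{10}$, each $L^-(k\delta)$ with $k\ge1$ occurs exactly once, where $\delta$ is the null root of $E_9$. For $k=1$ this is the fundamental module of \cite{CP1}. An affine subdiagram is not needed for extra summands to occur. In rank two with $a_{12}=a_{21}=-3$, formula (i) gives $m_\g=1,1,1,2,2,5,7$ for $\g=n(\a_1+\a_2)$, $n=1,\dots,7$.

\section{Automorphisms of $G/B$}

In this section $A$ may again be of any type. Let $\cG$ be the group of families $(g_\la)_{\la\in P^+}$, with $g_\la\in GL(L(\la))$, such that $g_\la\otimes g_\mu$ restricts to $g_{\la+\mu}$, taken modulo the scalar families. It contains $G$. By (F2) it preserves each cone $\cV_\la$. So it acts on every $X_J$, and the maps $p_\la$ are equivariant.

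Consider the families for which every $g_\la-1$ strictly raises the heights of weights. They form a subgroup $\cU$. Taking logarithms and using Lemma 2.2, we find
$$\cU=\exp\Big(\prod_{\b>0}\md_\b\Big).$$

For $\si\in\Aut(A)$ put $\si\Lambda_i=\Lambda_{\si(i)}$. By (F1), the substitutions $f_i\mapsto f_{\si(i)}$ and $v_\la\mapsto v_{\si\la}$ define maps $L(\la)\to L(\si\la)$, compatible with tensor products. In this way $\Aut(A,J)\ltimes\cG$ acts on $X_J$.

For $i\notin J$, let $\ell_i=\PP(\C v_{\la_J}+\C f_iv_{\la_J})$. These lines are the one dimensional Schubert varieties of $X_J$.

\begin{lem}
Let $\varphi:X_J\to X_{J'}$ be an isomorphism with $\varphi(x_J)=x_{J'}$. There is a bijection $\si:I\setminus J\to I\setminus J'$ with $\varphi_*[\ell_i]=[\ell_{\si(i)}]$ in homology. For each $\la\in\sum_{i\notin J}\Z^+\Lambda_i$ there is a unique linear isomorphism $g_\la:L(\la)\to L(\si\la)$ such that $g_\la v_\la=v_{\si\la}$ and $p_{\si\la}\varphi=g_\la p_\la$. Moreover $g_\la\otimes g_\mu$ restricts to $g_{\la+\mu}$.
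\end{lem}

\begin{proof}
By the Bruhat decomposition, the $[\ell_i]$ form a basis of $H_2(X_J,\Z)$. The coefficient of $[\ell_i]$ in the class of a curve is the degree of $\cL_{\Lambda_i}$ on that curve, so it is nonnegative. Thus the $[\ell_i]$ are the indecomposable effective classes, and this gives $\si$.

On a Schubert variety $Y$, the bundles $\varphi^*\cL_{\si\la}$ and $\cL_\la$ have the same first Chern class. They are isomorphic because $H^1(Y,\mathcal O_Y)=0$. Pull back linear forms and dualize. By (F3) we obtain a linear map from the span of $p_\la(Y)$ to $L(\si\la)$ which induces $p_{\si\la}\varphi$ on $Y$. The ratio of two such maps is a regular function on $Y$, and hence a constant. After normalization at $v_\la$, these maps therefore glue to $g_\la$. The same uniqueness shows that $\varphi^{-1}$ yields the inverse of $g_\la$, and that the last assertion holds.
\end{proof}

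We now identify an automorphism through its action on derivations, as is done for the nilradical in \cite{MZ}, Section 4.

\begin{thm}
Let $A$ be an indecomposable symmetrizable GCM. Then
$$\Aut(G/B)=\Aut(A)\ltimes\cG,\qquad\cG=G\,\cU,$$
and the stabilizer of $x_\emptyset$ in $\cG$ is $T\ltimes\cU$.
\end{thm}

\begin{proof}
The group $\cG$ acts trivially on $H_2(X_\emptyset,\Z)$, and $\Aut(A)$ acts faithfully there. With the uniqueness in Lemma 4.1, this shows that $\Aut(A)\ltimes\cG$ acts faithfully on $X_\emptyset$. Since $G$ is transitive, it remains to consider an automorphism $\varphi$ fixing $x_\emptyset$. Let $\si$ and $g=(g_\la)$ be as in Lemma 4.1.

Conjugation by $g$ is an automorphism of $\mD$. The element $gf_ig^{-1}$ kills $v_{\Lambda_j}$ for $j\ne\si(i)$, and it does not preserve $\C v_{\Lambda_{\si(i)}}$. By (\ref{kill}) and (\ref{dec}),
\begin{equation}\label{lead}
gf_ig^{-1}\in c_if_{\si(i)}+\mz+\ms,\qquad c_i\ne0 .
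\end{equation}
By Lemma 2.2, the components of elements of $\mz+\ms$ have nonnegative height. Conjugate a Serre relation by $g$ and take the part of lowest height. This gives $(\ad f_{\si(i)})^{1-a_{ij}}f_{\si(j)}=0$, so $a_{\si(i)\si(j)}\ge a_{ij}$ for $i\ne j$. Summation over $i$ and $j$ shows that equality holds. Thus $\si\in\Aut(A)$.

Composing with elements of $\Aut(A)$ and $T$, we may assume that $\si=1$ and that all $c_i=1$. By (\ref{lead}), the vector $gf_{i_1}\cdots f_{i_k}v_\la$ then equals $f_{i_1}\cdots f_{i_k}v_\la$ plus terms of greater height. So $g\in\cU$.
\end{proof}

The {\it complete Kac-Moody group} is the subgroup $\widehat G=G\exp(\widehat\mn^+)$ of $\cG$, where $\widehat\mn^+=\prod_{\a>0}\mg_\a$.

\begin{thm}
If $A$ is of infinite type, then $\widehat G\ne\cG$. If $A$ is indefinite, then $\widehat G$ is not normal in $\cG$. If $A$ is indefinite and nonsingular, then $\md/\mz$ is simple.
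\end{thm}

\begin{proof}
The stabilizer of $x_\emptyset$ in $\widehat G$ is $T\exp(\widehat\mn^+)$, so $\widehat G\cap\cU=\exp(\widehat\mn^+)$. The first assertion follows from Theorem 3.3(iii).

Let $A$ be indefinite. Then no $\g\in K$ vanishes on all the $\a_i^\vee$, so $\mn^+$ acts nontrivially on every $L^-(\g)$. If $\widehat G$ were normal, then conjugating $\exp(e_i)$ by $\exp(tD)$ would give $[D,e_i]\in\mn^+$ for all $D\in\md_\b$ with $\b>0$. Then $\mn^+$ would kill $\md/\tg$, a contradiction.

An ideal $\mathfrak a$ of $\md$ is graded. Suppose that it contains a homogeneous $D\notin\mz$. If $D\notin\mn^-$, then some $[D,f_i]$ is nonzero. This bracket is not in $\mz$, since $\md_{\a_i}=\tilde s_i\md_{-\a_i}\tilde s_i^{-1}=\C e_i$. Repeating this step, we get $\mathfrak a\cap\mn^-\ne0$, and so $\mathfrak a\supset\mg'$. Moreover $[\mg',\md]$ maps onto $\md/\tg$. If $A$ is nonsingular, then $\mg'=\mg$, and hence $\mathfrak a+\mz=\md$.
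\end{proof}

\section{Automorphisms of $G/P$}

In this section $A$ is of infinite type, and $J$ is any proper subset of $I$. We do not assume that $J$ is of finite type. A {\it line of type $i$} in $X_J$ is a $G$-translate of $\ell_i$. The variety $X_J$ can contain other lines in the same homology class, and the main point is to distinguish the two kinds.

\begin{lem}
An isomorphism $\varphi:X_J\to X_{J'}$ maps the lines of type $i$ onto the lines of type $\si(i)$, where $\varphi_*[\ell_i]=[\ell_{\si(i)}]$.
\end{lem}

\begin{proof}
Put $\la=\la_J$, $L=L(\la)$, $v=v_\la$ and $M=\Z^+\la$, and use the notation of Section 2 for this $M$. Let $\mathfrak l$ be generated by $\mh$ and the $e_j,f_j$ with $j\in J$, and put $\mathfrak p=\mathfrak l+\mn^+$. Let $V$ be the span of all $u\in L$ with $\C v+\C u\subset\cV_\la$. It is a $\mathfrak p$-submodule containing every $f_iv$.

\medskip\noindent{\bf Claim 1}. {\it If $\la-\a$ is a weight of $V$, then $2(\la|\a)\le\max_j(\a_j|\a_j)$.}

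Let $\C v+\C u\subset\cV_\la$ with $u\ne0$. Differentiate $(v+tu)^{\otimes n}\in L(n\la)$ at $t=0$. Lemma 2.1 gives $u\in\C v+\mfu^-v$. Let $\la-\a$ be a vertex of the convex hull of the weights occurring in $u$. Then $\a\in\Delta_+\cup\{0\}$. The corresponding component of $u$ is a limit of multiples of $T$-translates of $u$, so it defines a $T$-fixed point of $X_J$. Hence $\la-\a\in W\la$, and $2(\la|\a)=(\a|\a)\le\max_j(\a_j|\a_j)$. Claim 1 follows by convexity.

\medskip
Let $E_n\subset L(n\la)\otimes L$ be the span of all $x^{\otimes n}\otimes u$ with $\C x+\C u\subset\cV_\la$. It is the $\mg$-submodule generated by $v^{\otimes n}\otimes V$, so $E_n=U(\mfu^-)(v^{\otimes n}\otimes V)$. Let $\mE$ consist of the elements of $\mD(M)$ which preserve $E_n$ for all $n\ge1$. This subalgebra contains $\tg$, contains the homogeneous components of its elements, and is stable under the $\tilde s_i$. Put $\me=\mE\cap\md(M)$. The set of weights of $\me/\tg$ is then $W$-invariant.

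\medskip\noindent{\bf Claim 2}. {\it If $D\in\me\cap\ms$, then $DV\subset V$.}

We may take $D$ and $u\in V$ homogeneous. Then $v^{\otimes n}\otimes Du\in E_n$ for all $n$. Consider the map $U(\mfu^-)\otimes L\to L(n\la)\otimes L$ given by $y\otimes u'\mapsto y(v^{\otimes n}\otimes u')$. It is triangular, with leading term $yv^{\otimes n}\otimes u'$. By (F1), it is bijective in the weight in question when $n$ is large. So $Du\in V$.

\medskip\noindent{\bf Claim 3}. {\it If $\b$ is a weight of $\me\cap\ms$, then the coefficient of $\a_i$ in $\b$ is nonnegative for every $i\notin J$.}

Suppose not. Choose an additive map $d:Q\to\Z$ with $d(\a_j)=0$ for $j\in J$ and $d(\a_i)>0$ for $i\notin J$, which is negative on some weight of $\me\cap\ms$. If $D\in\me_\b$ is terminal, with $[D,f_i]\notin\ms$, then Claim 2 gives
\begin{equation}\label{inV}
0\ne Df_iv\in V_{\la+\b-\a_i}.
\end{equation}
By Claim 1 and (\ref{term}), $d$ is bounded below on the weights of $\me\cap\ms$. Let $-m<0$ be its minimum. By (\ref{dec}), this is also the minimum of $d$ on the weights of $\me/\tg$. By (\ref{term}), it is attained by a terminal element.

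Let $D\in\me_\b$ be any terminal element with $d(\b)=-m$, and let $[D,f_i]\notin\ms$. Then $i\notin J$, because $f_j\in\ms$ for $j\in J$. By (\ref{dec}), $\b-\a_i$ is a negative root. Since $\b$ is a weight of $\me/\tg$, we have $d(w\b)\ge-m$ for all $w\in W$. For $w=s_i$ this gives $\b(\a_i^\vee)\le0$. Hence $(\b-\a_i)(\a_i^\vee)<0$, and so $\b$ is itself a negative root. If $\b$ is real, then $-\b\in W\b$. If $\b$ is imaginary, then every $w\b$ is negative. In both cases $|d(w\b)|\le m$ for all $w$.

The vectors $\xi\in\mathbb R\otimes Q$ for which $d$ is bounded on $W\xi$ form a $W$-stable subspace, and it contains $\b$. Suppose that $\b(\a_j^\vee)\ne0$ for some $j$. Then this subspace contains $\a_j$, and hence all simple roots, as $A$ is indecomposable. So there are only finitely many distinct maps $d\circ w$. Their sum is $W$-invariant, and is therefore zero on $Q$. But this sum is positive on a positive imaginary root with support $I$, and such a root exists (cf.~\cite{Kac}, 5.6). This contradiction shows that $\b(\a_j^\vee)=0$ for all $j$.

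This is impossible if $A$ is indefinite. So $A$ is of affine type $X_N^{(r)}$, and $\b=-k\delta$ with $k=m/d(\delta)$.

{\bf Case 1}: $r\mid k$. Normalize the form as in \cite{Kac}, 6.2. Then $\max_j(\a_j|\a_j)=2r$, and $(\la|\delta)\ge1$ is the level of $\la$. So $2(\la|\a_i+k\delta)>2r$. This contradicts (\ref{inV}) and Claim 1.

{\bf Case 2}: $r\nmid k$. For $j\in J$ we have $[D,f_j]=0$. Otherwise (\ref{term}) would give a terminal element with the same value of $d$ and with degree different from $-k\delta$. For $j\notin J$ we have $[D,f_j]\in\mfu^-$, by the minimality of $-m$. Thus $\ad D$ is a derivation of $\mn^-$. By (F4) there is $y\in\mg_{-k\delta}$ such that $D-y$ commutes with $\mn^-$. Hence $f_j^{\la(\a_j^\vee)+1}yv=0$ for all $j$. Since $yv$ has $\a_j^\vee$-eigenvalue $\la(\a_j^\vee)$, the theory of $sl_2$-modules gives $e_jyv=0$ for all $j$. So $yv=0$, and $y=0$ by (\ref{kill}). Then $D$ commutes with $f_i$, a contradiction. This proves Claim 3.

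\medskip
For $i\notin J$, let $L_i$ be the sum of the $L_{\la-\a}$ with $\a\in\a_i+\sum_{j\in J}\Z^+\a_j$. It is the simple $\mathfrak l$-module with highest weight vector $f_iv$. Let $\mE_0=\mz\oplus(\mE\cap\ms)$ be the stabilizer of $\C v$ in $\mE$. It contains the image of $\mathfrak p$.

\medskip\noindent{\bf Claim 4}. {\it The spaces $\C v+L_i$ are the minimal $\mE_0$-submodules of $L$ which properly contain $\C v$.}

They are submodules by Claim 3. Any $\mathfrak p$-submodule properly containing $\C v$ contains a weight vector $u\notin\C v$ with $e_ju\in\C v$ for all $j$. Since $L$ is simple, some $e_iu$ is nonzero. Then $u\in\C f_iv$, and the submodule contains $L_i$.

\medskip\noindent{\bf Claim 5}. {\it A line of $X_J$ through $x_J$ has type $i$ if and only if it lies in $\PP(\C v+L_i)$.}

The copy of $SL_2$ attached to $\a_i$ is transitive on $\ell_i$. So the lines of type $i$ through $x_J$ are the $P_J$-translates of $\ell_i$, and these lie in $\PP(\C v+L_i)$. Conversely, let $0\ne u\in L_i\cap\cV_\la$. Project the equation $\Omega(u\otimes u)=(\la|\la)u\otimes u$ to $L_i\otimes L_i$. Only the Casimir tensor of $\mathfrak l$ contributes, and $(\la|\la)=(\la-\a_i|\la-\a_i)$. By (F2) for $\mathfrak l$, the point $[u]$ is conjugate to $[f_iv]$ under the group generated by $\exp(te_j)$ and $\exp(tf_j)$ with $j\in J$. This group fixes $v$, so Claim 5 follows.

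\medskip
Since $G$ is transitive and preserves types and homology classes, it is enough to treat lines through $x_J$ when $\varphi(x_J)=x_{J'}$. By Lemma 4.1, $\varphi$ is induced by a linear isomorphism $g$ with $g\cV_\la=\cV_{\la_{J'}}$. The spaces $L(n\la)$ and $E_n$ are determined by the cone. So $g$ conjugates $\mE_0$ to its analogue for $J'$. By Claims 4 and 5, $\varphi$ maps the lines of type $i$ through $x_J$ onto the lines of one type through $x_{J'}$. Their homology class shows that this type is $\si(i)$.
\end{proof}

\begin{thm}
Let $A$ be an indecomposable symmetrizable GCM of affine or indefinite type, and let $J$ be any proper subset of $I$. Then
$$\Aut(G/P_J)=\Aut(A,J)\ltimes\cG,\qquad\cG=G\cdot\exp\Big(\prod_{\b>0}\md_\b\Big),$$
where $\md$ is described by Theorems 2.4 and 3.3.
\end{thm}

\begin{proof}
Keep the notation $\la$, $L$, $v$. For $i\notin J$, consider the pairs consisting of a line of type $i$ and a point on it. They form the $G$-orbit of $[v\otimes(v\wedge f_iv)]$ in $\PP(L\otimes\Lambda^2L)$. The vector $v\otimes(v\wedge f_iv)$ is a highest weight vector of weight $3\la-\a_i$. By (F3), this orbit is $X_{J(i)}$, where
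$$J(i)=\{j\in J\mid a_{ji}=0\}.$$
Forgetting the line is the natural projection $X_{J(i)}\to X_J$.

Let $\varphi:X_J\to X_{J'}$ be an isomorphism. By Lemma 4.1 and the transitivity of $G$, it is induced by a linear map $g$. By Lemma 5.1, $g\otimes\Lambda^2g$ gives an isomorphism $X_{J(i)}\to X_{J'(\si(i))}$ covering $\varphi$. If $J\ne\emptyset$, we can choose $i\notin J$ joined to $J$, and then $J(i)\ne J$. By repetition, $\varphi$ lifts to an isomorphism $X_\emptyset\to X_{J''}$. Comparing the ranks of $H_2$ gives $J''=\emptyset$.

Now take $J'=J$. By Theorem 4.2, the lift lies in $\si\cG$ for some $\si\in\Aut(A)$. The projection $\pi:X_\emptyset\to X_J$ kills the class $[\ell_j]$ exactly when $j\in J$, so $\si(J)=J$. As $\pi$ is surjective and equivariant, $\varphi$ is induced by an element of $\Aut(A,J)\ltimes\cG$.

Finally, suppose that an element $a$ of this group acts trivially on $X_J$. Its diagram part fixes every $i\notin J$, so $a$ permutes the lines of type $i$ in $X_\emptyset$. The projection $X_\emptyset\to X_{J(i)}$ sends $x$ to the pair $(\pi(\ell),\pi(x))$, where $\ell$ is the line of type $i$ through $x$. Hence $a$ acts trivially on $X_{J(i)}$. By repetition it acts trivially on $X_\emptyset$, and $a=1$ by Theorem 4.2.
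\end{proof}

\noindent{\bf Remark 3}. The same proof shows that $X_J\simeq X_{J'}$ if and only if $J'=\si(J)$ for some $\si\in\Aut(A)$. Lemma 5.1 fails in finite type. For example, automorphisms of the flag variety $\PP^{2l-1}$ of type $C_l$ $(l\ge2)$ need not preserve isotropic lines. Theorem 5.2 shows that the exceptions in \cite{De} have no counterpart in infinite type. Our arguments use symmetrizability and characteristic zero, and we make no claim without these assumptions.

\end{document}
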